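\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\pd}{\prec_{\mathrm d}}
\numberwithin{equation}{section}

\title{Closed exact Lagrangians in symplectizations of tight contact $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the symplectization of a tight contact $3$-manifold can contain a closed embedded exact Lagrangian surface. The examples form an infinite family of positive contact surgeries on torus knots. The family begins with $(+1)$-surgery on the right-handed trefoil, and all its members have nonzero Ozsv\'ath--Szab\'o invariant. In these manifolds a Legendrian link has an exact Lagrangian filling as soon as it is null-homologous mod $2$, and in half of them every Legendrian link has one. Both results come from a stabilized Legendrian knot which bounds an exact Lagrangian M\"obius band. We also determine, in an arbitrary contact $3$-manifold, the possible positive ends of an exact Lagrangian cobordism whose negative end is a given stabilized link.
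\end{abstract}

\maketitle

\section{Introduction}

In this paper we use the elementary Lagrangian cobordisms of Ekholm--Honda--K\'alm\'an \cite{EHK} to show that two basic rigidity statements fail in certain tight contact $3$-manifolds. One is that a symplectization contains no closed exact Lagrangian. The other is that a stabilized Legendrian knot has no exact filling.

\subsection{Preliminaries}

Let $(M,\xi=\ker\alpha)$ be a connected contact $3$-manifold, with symplectization $(\R\times M,d(e^t\alpha))$. The two stabilizations of an oriented Legendrian knot $\Lambda$ are written $S_\pm\Lambda$. A component of a Legendrian link is \emph{stabilized} if, up to Legendrian isotopy, the link is obtained from another one by applying $S_+$ or $S_-$ to that component.

\begin{defn}
Let $\Lambda_\pm\subset M$ be Legendrian links, possibly empty. An \emph{exact Lagrangian cobordism} with negative end $\Lambda_-$ and positive end $\Lambda_+$ is a properly embedded surface $L\subset\R\times M$ such that:
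\begin{enumerate}
\item $L$ agrees with $\R\times\Lambda_\pm$ for $\pm t\gg0$;
\item $e^t\alpha|_L=df$ for a function $f$ which is constant for $t\gg0$ and for $t\ll0$.
\end{enumerate}
If such an $L$ exists we write $\Lambda_-\prec\Lambda_+$. It is a \emph{filling} of $\Lambda_+$ if $\Lambda_-=\varnothing$, and a \emph{cap} of $\Lambda_-$ if $\Lambda_+=\varnothing$.
\end{defn}

In contrast with \cite{EHK}, we do not require $L$ to be orientable. Condition (2) makes a concatenation of exact cobordisms exact. Following \cite[Section 6]{EHK}, a cobordism is \emph{decomposable} if it is a concatenation of cobordisms induced by Legendrian isotopies and of minimum and saddle cobordisms supported in Darboux charts. We write $\Lambda_-\pd\Lambda_+$ if a decomposable cobordism exists.

\subsection{Fillings, caps and closed Lagrangians}

In the standard $\R^3$, a filling induces an augmentation of the Legendrian DGA \cite{EHK}. Stabilized links have no augmentation, and neither do links with a cap \cite{DR1}. So the fillable links are rigid objects, and much work has gone into telling their fillings apart; see for instance \cite{Pan,CG}.

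The flexible side of the theory concerns the negative end. A genus two cap of a stabilized unknot, derived from work of Sauvaget, is mentioned in \cite[Section 8.1]{EHK}. Lin \cite{Lin} proved that every Legendrian knot in the standard $S^3$ has a cap after enough stabilizations. Capovilla-Searle and Traynor \cite{CT} constructed nonorientable exact cobordisms between stabilized knots in $\R^3$. Dimitroglou Rizell and Golovko \cite{DR3,DRG} constructed knotted and nonregular concordances between highly stabilized knots.

A link with both a filling and a cap produces a closed exact Lagrangian in $\R\times M$. By Gromov's theorem \cite{Gr}, this cannot happen when $M$ has a Liouville filling. It does happen when $M$ is overtwisted. In higher dimensions this is due to Murphy \cite{Mur}, following an example of Muller \cite{Mul}. In dimension three, Dimitroglou Rizell \cite{DR2} constructed exact tori and Klein bottles. To our knowledge all previous examples in dimension three are overtwisted, and one might expect closed exact Lagrangians to characterize overtwistedness. We show that they do not.

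\subsection{Main results}

For $n\geq1$, let $K_n$ be the Legendrian right-handed $(2,2n+1)$-torus knot in the standard $S^3$ with maximal Thurston--Bennequin invariant $2n-1$. For an integer $p\geq 2n$, let $M_{n,p}$ be any contact manifold obtained by contact $(p-2n+1)$-surgery on $K_n$. Its underlying manifold is the smooth $p$-surgery. For example, $M_{1,2}$ is contact $(+1)$-surgery on the trefoil.

Lisca and Stipsicz \cite{LS} proved that every $M_{n,p}$ has nonzero Ozsv\'ath--Szab\'o invariant. In particular, \emph{every $M_{n,p}$ is tight}.

\begin{thm}\label{thm:closed}
If $2n\leq p\leq 4n-1$, then the symplectization of the tight contact manifold $M_{n,p}$ contains a closed embedded exact Lagrangian surface.
\end{thm}

\begin{thm}\label{thm:fill}
If $2n\leq p\leq 4n-1$, then a Legendrian link in $M_{n,p}$ has an exact Lagrangian filling if and only if its class in $H_1(M_{n,p};\Z/2)$ is zero. The filling can be chosen decomposable. In particular, for odd $p$ every Legendrian link in $M_{n,p}$ is fillable.
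\end{thm}

Both theorems follow from the next two. The first is the main geometric input and is proved in Section~\ref{sec:surgery}.

\begin{thm}\label{thm:mobius}
If $2n\leq p\leq 4n-1$, then $M_{n,p}$ contains a stabilized Legendrian knot which is filled by a decomposable exact Lagrangian M\"obius band.
\end{thm}

The second holds in every contact $3$-manifold. It extends the constructions of \cite{CT,Lin}.

\begin{thm}\label{thm:flex}
Let $\Lambda_\pm$ be Legendrian links in a connected contact $3$-manifold $M$, and suppose that $\Lambda_-$ has a stabilized component. Then $\Lambda_-\prec\Lambda_+$ if and only if $[\Lambda_-]=[\Lambda_+]$ in $H_1(M;\Z/2)$. If the classes agree and $\Lambda_+\neq\varnothing$, then $\Lambda_-\pd\Lambda_+$.
\end{thm}

Lisca and Stipsicz used gauge theory to show that the smooth $p$-surgery on $K_n$ has no fillable contact structure for $2n-1\leq p<4n$. Theorem~\ref{thm:closed} reaches the upper end of this range, and it gives a geometric reason for the absence of Liouville fillings (Corollary~\ref{cor:nofill}). It is also a geometric counterpart of Avdek's theorem \cite{Av} that the contact homology of $M_{1,2}$ vanishes; see \cite{ALZ} for recent algebraic results on $(+1)$-surgeries.

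The closed surfaces we construct are nonorientable. A closed orientable Lagrangian in $\R\times M$ must be a torus, and we do not decide whether an exact torus can occur when $M$ is tight.

The idea behind Theorem~\ref{thm:mobius} is to find one convex torus that can be thickened in two ways. The first thickening is a standard neighborhood of a Legendrian knot, and it provides a M\"obius filling of a Legendrian divide of the torus. The second thickening has the opposite sign, and it provides a destabilization of the same divide. The latter mechanism is the one behind the Legendrian large cables of Yasui \cite{Ya}, as explained by McCullough \cite{Mc}. The existence of the second thickening is an instance of the stabilization relations among non-loose torus knots found by Etnyre--Min--Mukherjee \cite{EMM}. We give direct proofs of both facts.

\medskip\noindent
{\em Outline of the paper.} In Section~\ref{sec:cob} we prove Theorem~\ref{thm:flex} and construct the M\"obius filling in a solid torus. Section~\ref{sec:convex} recalls what we need about convex tori and proves two lemmas. In Section~\ref{sec:surgery} we prove Theorem~\ref{thm:mobius}. Section~\ref{sec:appl} contains the proofs of Theorems~\ref{thm:closed} and~\ref{thm:fill}, followed by some remarks and questions.

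\section{Lagrangian cobordisms with a stabilized end}\label{sec:cob}

\subsection{Fronts and saddles}

We record a front as a word read from left to right, with the strands numbered from the top. The letter $l_i$ is a left cusp which creates strands $i$ and $i+1$. The letter $r_i$ is a right cusp which joins them, and $\sigma_i$ is a crossing between them. Letters involving disjoint strands commute, after renumbering. We write $\simeq$ for Legendrian isotopy and use the Reidemeister moves
\[
l_i\sigma_{i+1}r_i\simeq 1\simeq l_{i+1}\sigma_ir_{i+1},\qquad
l_i\simeq l_{i+1}\sigma_i\sigma_{i+1},\qquad
\sigma_i\sigma_{i+1}\sigma_i\simeq\sigma_{i+1}\sigma_i\sigma_{i+1}.
\]
On a single strand, $l_2r_1$ and $l_1r_2$ are zigzags of opposite signs.

If the front at the negative end of a saddle cobordism contains the facing cusps $r_il_i$, then the front at the positive end is obtained by deleting these two letters. This move is local and does not depend on orientations. The reverse operation is called a \emph{pinch}.

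\subsection{Changing the number of stabilizations}

In this subsection all stabilizations are applied to one fixed component of a link $\Lambda$.

\begin{lemma}\label{lem:moves}
We have {\rm(1)} $S_+S_-\Lambda\pd\Lambda$ and {\rm(2)} $S_\pm\Lambda\pd S_+S_-\Lambda$.
\end{lemma}

\begin{proof}
(1) This move appears in \cite[Section 8.2]{EHK}. A saddle turns the pair of zigzags $l_2r_1\,l_1r_2$ into $l_2r_2$, which is isotopic to $l_2r_2\,l_2\sigma_1r_2$. A second saddle gives $l_2\sigma_1r_2\simeq1$.

(2) We first recall the standard saddle from $\sigma_1$ to $\sigma_1^2$; compare \cite{CZ}. We have
\[
\sigma_1\simeq(l_3\sigma_2r_3)\,\sigma_1\,(l_3\sigma_2r_3)\simeq l_3\sigma_2\sigma_1\,(r_3l_3)\,\sigma_2r_3,
\]
and deleting $r_3l_3$ gives
\[
l_3\sigma_2\sigma_1\sigma_2r_3\simeq l_3\sigma_1\sigma_2\sigma_1r_3\simeq\sigma_1(l_3\sigma_2r_3)\sigma_1\simeq\sigma_1^2.
\]

Next, a crossing adjacent to a left cusp is a stabilization:
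\[
l_1\,l_2r_1\simeq l_1l_3\sigma_2\sigma_3r_1\simeq l_1\,(l_1\sigma_2r_1)\,\sigma_1\simeq l_1\sigma_1.
\]
The crossing reverses the direction in which the cusp is traversed, so the sign of the stabilization is determined by that direction. A first Reidemeister move creates a left cusp of either direction. Hence either of $S_\pm\Lambda$ can be obtained from $\Lambda$ by replacing a suitable cusp $l_1$ by $l_1\sigma_1$. The saddle above turns this into $l_1\sigma_1^2$. The result is a double stabilization of $\Lambda$ in which the cusp has its original direction, so it is $S_+S_-\Lambda$.
\end{proof}

\begin{lemma}\label{lem:any}
If $(a,b)\neq(0,0)$, then $S_+^aS_-^b\Lambda\pd S_+^{a'}S_-^{b'}\Lambda$ for all $a',b'\geq0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:moves}(2), a stabilization of one sign lets us add one of the other sign. We can therefore reach $S_+^{a'+j}S_-^{b'+j}\Lambda$ for large $j$. Now apply Lemma~\ref{lem:moves}(1) $j$ times.
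\end{proof}

\subsection{Band surgeries}

We use the theorem of Fuchs--Tabachnikov \cite{FT}, which is valid in every contact $3$-manifold \cite{DG}: smoothly isotopic Legendrian links become Legendrian isotopic after suitable stabilizations of their components.

\begin{lemma}\label{lem:band}
Suppose that every component of $\Lambda_-$ is stabilized, and that the smooth link types of $\Lambda_-$ and $\Lambda_+$ differ by one band surgery. Then $\Lambda_-\pd\Lambda_+$.
\end{lemma}

\begin{proof}
Move $\Lambda_+$ and the band by a smooth isotopy so that the band lies in a Darboux ball and the surgery is the pinch of two parallel Legendrian strands. Approximate the rest of the link by Legendrian arcs. We obtain Legendrian links $\Lambda'_-\pd\Lambda'_+$ which agree outside the ball and are smoothly isotopic to $\Lambda_-$ and $\Lambda_+$.

Add $k$ zigzags of each sign to every arc and every closed component outside the ball. This does not affect the saddle. For large $k$, the Fuchs--Tabachnikov theorem shows that $\Lambda'_\pm$ is obtained from $\Lambda_\pm$ by stabilizing each component at least once. Applying Lemma~\ref{lem:any} to each component gives
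\[
\Lambda_-\pd\Lambda'_-\pd\Lambda'_+\pd\Lambda_+. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
The homological condition is clearly necessary, so assume it holds. We may connect all the components of $\Lambda_-$ by saddles which avoid a chosen zigzag: create a cusp on one component and push it along a Legendrian arc until it faces a cusp on another. So we may assume that $\Lambda_-$ is a stabilized knot.

Suppose that $\Lambda_+\neq\varnothing$. The two links cobound a connected surface in $[0,1]\times M$. Hence their smooth types are related, through nonempty links, by band surgeries and by births and deaths of split unknots. In the presence of another component, a birth or a death has the same effect on the link type as a band surgery. So the link types are related by a sequence of band surgeries, which we may take to be nonempty. Choose for each intermediate link type a Legendrian representative all of whose components are stabilized, and apply Lemma~\ref{lem:band} repeatedly.

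Now suppose that $\Lambda_+=\varnothing$. By \cite{Lin}, some stabilized unknot $U'$ has an exact cap in the symplectization of the standard $S^3$. The projection of the cap to $S^3$ is compact and misses a point, so after rescaling the cap lies over a Darboux ball of $M$. By the previous case, $\Lambda_-\pd U'\prec\varnothing$.
\end{proof}

\subsection{A M\"obius filling}

Identify a standard neighborhood of a Legendrian knot with a neighborhood of the zero section in $J^1S^1$. Cables are taken with respect to the contact framing.

\begin{lemma}\label{lem:mobius}
Let $N$ be a standard neighborhood of a Legendrian knot, and let $C\subset N$ be a Legendrian $(2,-1)$-cable of its core. If $C$ has twisting number $0$ relative to the cabling torus, then $C$ is filled by a decomposable M\"obius band in $\R\times N$.
\end{lemma}

\begin{proof}
Smoothly, $C$ is the closed $2$-braid with one negative crossing. The twisting condition says that $tb(C)=-2$ in $J^1S^1$. By the classification of Legendrian $2$-braid patterns \cite{EV}, there are exactly two such Legendrian knots up to isotopy. They are the closures of the two-strand words
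\[
w=l_3\sigma_2r_1\qquad\text{and}\qquad w=l_1\sigma_2r_3 .
\]
The closure of $w$ is the positive end of a saddle whose negative end is the closure of $w\,r_1l_1$, that is, the knot $l_1wr_1$. In both cases, commuting distant cusps gives
\[
l_1wr_1\simeq l_1(l_1\sigma_2r_1)r_1\simeq l_1r_1 .
\]
This is the standard unknot, which is filled by a minimum cobordism. The resulting filling has one minimum, one saddle and connected boundary, so it is a M\"obius band. Rescaling the fibers of $J^1S^1$ places it over $N$.
\end{proof}

\section{Convex tori}\label{sec:convex}

\subsection{Review}

We use the classification of tight structures on solid tori and thickened tori, due to Giroux and Honda \cite{Gi,H1}. Given a meridian $\mu$ and a longitude $\lambda$, the curve $\lambda+s\mu$ has \emph{slope} $s$, and $\mu$ has slope $\infty$. The geometric intersection number of two slopes is $|s\cdot s'|$, and they are \emph{adjacent} if it equals $1$. The slope of a convex torus is that of its dividing curves. Convex tori have two dividing curves and are in standard form, unless we say otherwise.

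\begin{enumerate}
\item[(T1)] Suppose that a Legendrian curve lies on an embedded torus and has twisting $-k\leq0$ relative to it. Then the torus can be perturbed, relative to the curve, to be convex with a dividing set (possibly with many components) which meets the curve in $2k$ points. On a convex torus of slope $s$, the Legendrian divides have twisting $0$, and ruling curves of slope $s'$ have twisting $-|s\cdot s'|$.

\item[(T2)] In a tight solid torus with convex boundary, the slopes of concentric convex tori increase in $\R\cup\{\infty\}$ from the meridian slope to the boundary slope. All intermediate slopes occur, and the meridian slope does not. Likewise all intermediate slopes occur in a tight $T^2\times I$. If the boundary has more than two dividing curves, there is a parallel convex torus inside with the same slope and two dividing curves. A tight solid torus whose dividing set consists of two longitudes is a standard neighborhood $N(\Lambda)$ of a Legendrian knot.

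\item[(T3)] A \emph{basic slice} $(s,s')$ is a tight, minimally twisting $T^2\times I$ whose boundary slopes $s,s'$ are adjacent. There are two for given slopes, and they have opposite relative Euler classes. The layers $N(\Lambda)\setminus N(S_\pm\Lambda)$ represent both. When a basic slice is cut into thinner ones, the two possibilities give opposite structures on each piece. For an integer $j$, the slices $(i,i+1)$ in a basic slice $(j,\infty)$ all correspond to stabilizations of the same sign.

\item[(T4)] (Shuffling.) Consider a tight, minimally twisting stack of basic slices whose slopes are all adjacent to a fixed slope outside its range. Taking that slope as the meridian, the stack is the layer between $N(\Lambda)$ and a standard neighborhood of a multiple stabilization of $\Lambda$. Stabilizations commute, so the stack can be cut into slices whose signs occur in any order.

\item[(T5)] Let a basic slice have boundary tori $T$ and $T'$ of slopes $s$ and $s'$. A ruling curve of slope $s$ on $T'$ is Legendrian isotopic, within the slice, to a stabilization of either Legendrian divide of $T$. The sign of the stabilization is determined by the relative Euler class, and the two basic slices give opposite signs. This is read off from a convex annulus between the two curves; see \cite{EH}.
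\end{enumerate}

\subsection{Divides on a mixed torus}

A torus as in the next lemma is \emph{mixed} in the terminology of \cite{CM}. Compare the lemma with \cite{Mc}.

\begin{lemma}\label{lem:mixed}
Let $T$ be a convex torus of integer slope $j$ in a contact manifold. Suppose that $T$ lies between basic slices $(j-1,j)$ and $(j,j+1)$ which correspond to stabilizations of opposite signs. Then the Legendrian divides of $T$ are stabilized.
\end{lemma}

\begin{proof}
After choosing an orientation, we identify the union of the two slices with
\[
N(\Lambda_0)\setminus N(S_-\Lambda_1),\qquad\text{where }\Lambda_1=S_+\Lambda_0\text{ and }T=\pa N(\Lambda_1).
\]
In the model $N(\Lambda_1)=\{y^2+z^2\leq1\}\subset J^1S^1$, the divides of $T$ are the two Reeb push-offs $\Lambda_1^{\pm}=\{y=0,\ z=\pm1\}$. We treat $\Lambda_1^+$; the other case is the same with the push-offs exchanged.

Let $\rho$ be a ruling curve of slope $j$ on $\pa N(\Lambda_0)$. By (T5), $\rho$ is isotopic in $N(\Lambda_0)\setminus N(\Lambda_1)$ to a stabilization of $\Lambda_1^-$. In $N(\Lambda_0)$ the rotation numbers satisfy
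\[
\operatorname{rot}(\rho)=\operatorname{rot}(\Lambda_0)=\operatorname{rot}(\Lambda_1^-)-1,
\]
so this stabilization is negative. Thus the link $\Lambda_1\cup S_-\Lambda_1^-$ is isotopic to $\Lambda_1\cup\rho$. In the latter link $\Lambda_1$ is stabilized, because it destabilizes to $\Lambda_0$ in the interior of $N(\Lambda_0)$.

The Reeb flow carries the ordered pair $(\Lambda_1,\Lambda_1^-)$ to $(\Lambda_1^+,\Lambda_1)$. Hence $\Lambda_1^+$ is stabilized in the complement of $S_-\Lambda_1$ in $N(\Lambda_0)$. The isotopies involved avoid a thin standard neighborhood of $S_-\Lambda_1$. They therefore take place in the union of the two slices and invariant collars of its boundary, and this union embeds in the given manifold.
\end{proof}

\subsection{Circle bundles over a pair of pants}

The following lemma is standard; compare \cite{H2}. Let $P$ be a pair of pants. We call the slope of the $S^1$-factor of $P\times S^1$ \emph{vertical}.

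\begin{lemma}\label{lem:pants}
Let $P\times S^1$ be contained in a tight contact manifold, and suppose that its complement consists of three solid tori. Assume that each boundary torus is convex with two vertical dividing curves. Fill one boundary torus with a standard solid torus $N(L)$ whose meridian meets the fiber once. Then the result is an $I$-invariant $T^2\times I$, and $L$ is a Legendrian divide on one of its tori.
\end{lemma}

\begin{proof}
We first show that every boundary-parallel convex torus in $P\times S^1$ has vertical slope. Suppose that one does not. Near another boundary component there is a Legendrian fiber with twisting $0$. By (T1), a further parallel convex torus passes through this fiber and has vertical slope. The collar it bounds contains convex tori of all slopes, including the meridian slope of the adjacent solid torus. This contradicts tightness, by (T2).

Now take a convex section, again denoted $P$, whose boundary consists of ruling curves and includes the meridian of $N(L)$. Each component of $\pa P$ meets the dividing set in two points. Suppose that some dividing arc is boundary-parallel. Then a curve parallel to that boundary component misses the dividing set and can be Legendrian realized with twisting $0$. A boundary-parallel convex torus through this curve is not vertical, a contradiction.

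An arc from one boundary component to itself which separates the other two would force boundary-parallel arcs at those two. So the dividing set consists of three arcs, one for each pair of boundary components. By \cite[Section 4.3]{H2}, the contact structure is the $S^1$-invariant one with this dividing set. Filling with $N(L)$ joins two of the arcs. The result is the $S^1$-invariant structure over an annulus with two spanning arcs, which is an $I$-invariant neighborhood of a convex torus. The knot $L$ is the fiber over a point of one of the arcs, so it is a Legendrian divide.
\end{proof}

\section{Contact surgeries on $(2,2n+1)$-torus knots}\label{sec:surgery}

Fix $n\geq1$ and $2n\leq p\leq4n-1$. Put $M=M_{n,p}$ and $m=4n+2$, so that
\begin{equation}\label{eq:range}
p+2\leq m-1 .
\end{equation}
We use repeatedly that $M$, and hence every subset of $M$, is tight.

\subsection{The surgery solid torus}

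On tori parallel to the boundary of the knot exterior we measure slopes using the meridian and the Seifert longitude of $K_n$. The surgery solid torus has meridian slope $p$ and boundary slope $2n-1$. Its slopes increase from $p$ through $\infty$ to $2n-1$, so it contains a convex torus $T_\infty$ of slope $\infty$. Let $N$ be the solid torus bounded by $T_\infty$, and let $E_\infty$ be the other side.

Since $\infty$ is adjacent to $p$, the solid torus $N$ is a standard neighborhood of a Legendrian knot. In the meridian and contact longitude of that knot, the slope $p+j$ becomes $-1/j$. By (T3), $T_\infty$ has a collar in $N$ which is a basic slice $(p+1,\infty)$, and both basic slices occur. We label the two choices by $\beta\in\{+,-\}$, according to the following rule.

In the slice labelled $\beta$, choose nested convex tori $T_j^\beta$ of slopes $j=p+1,\dots,m$. Let $E_j^\beta$ be the side of $T_j^\beta$ which contains $E_\infty$. Fill $E_m^\beta$ with a standard solid torus along the meridian of $K_n$. This gives a contact $3$-sphere $Y^\beta$, which need not be tight, and a Legendrian knot $L^\beta\subset Y^\beta$ with exterior $E_m^\beta$. Orient $L^\beta$ like $K_n$. By (T3), we can assign the labels so that
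\begin{equation}\label{eq:label}
E_j^\beta\ \text{ is the exterior of }\ S_\beta^{\,m-j}L^\beta\qquad(p+1\leq j\leq m).
\end{equation}

\subsection{A second destabilization}

\begin{prop}\label{prop:second}
For at least one of the two signs $\beta$, the knot $S_\beta L^\beta\subset Y^\beta$ is also a stabilization of sign $-\beta$.
\end{prop}

\begin{proof}
The exterior of the torus knot is Seifert fibered over a disk, with singular fibers $F_1$ of order $2$ and $F_2$ of order $2n+1$. On its boundary the regular fiber has slope $m$. Twisting numbers of Legendrian regular fibers are taken relative to the fibration.

A torus around $F_1$ or $F_2$ is a Heegaard torus of $S^3$. On these tori we use the coordinates in which the meridian of $F_1$ has slope $\infty$ and the meridian of $F_2$ has slope $0$. The regular fiber has slope $f=n+\frac12$. Slopes increase as we move from $F_1$ toward $F_2$. So a tight solid torus around $F_2$ with boundary slope $s>0$ contains convex tori of all slopes in $[s,\infty]$.

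\medskip\noindent
{\em Step 1: a basic slice which does not depend on $\beta$.}
A ruling curve of slope $m$ on $T_\infty$ is a regular fiber with twisting $-1$. Push it into the interior of $E_\infty$ and pass a convex torus around $F_2$ through it. By (T1), the slope $s$ of this torus satisfies $|s\cdot f|\leq1$. Hence $n\leq s\leq n+1$. Inside it we therefore find a solid torus $U\subset E_\infty$ around $F_2$ with boundary slope $n+1$. We also find a collar $B_0$ of $\pa U$ in $U$ which is a basic slice $(n+1,\infty)$. These choices are made once, for both values of $\beta$.

\medskip\noindent
{\em Step 2: $L^\beta$ is a divide on a Heegaard torus.}
The divides of $T_m^\beta$ are regular fibers with twisting $0$. An invariant collar of $T_m^\beta$ contains parallel copies of them. Use two such copies, together with (T1) and (T2), to find disjoint solid tori $V_1,V_2\subset E_m^\beta$ around $F_1$ and $F_2$. We can arrange that $U\subset V_2$ and that both boundaries are convex, of slope $f$, with two dividing curves.

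The complement of $V_1\cup V_2$ in $E_m^\beta$ is $P\times S^1$. It satisfies the hypotheses of Lemma~\ref{lem:pants} as a subset of $M$. Absorbing the resulting invariant layer, we may write $Y^\beta=V_1\cup V_2$, with $L^\beta$ a Legendrian divide of the common boundary.

\medskip\noindent
{\em Step 3: the choice of $\beta$.}
Since $V_2$ is tight, $V_2\setminus U$ is a basic slice $(f,n+1)$. Together with $B_0$ it forms a minimally twisting stack with slopes $f$, $n+1$, $\infty$, all of which are adjacent to $n$. By (T4) we can move the sign of $B_0$ to the outside. Thus $\pa V_2$ has a collar $B$ in $V_2$ which is a basic slice $(f,n+1)$ and whose relative Euler class is determined by that of $B_0$. In particular, this class is the same for both values of $\beta$.

Let $T'$ be the boundary torus of $B$ of slope $n+1$, and let $L'$ be a ruling curve of slope $f$ on $T'$. By (T5), $L'$ is Legendrian isotopic in $Y^\beta$ to $S_\epsilon L^\beta$, for a sign $\epsilon$ which does not depend on $\beta$. We now choose $\beta=\epsilon$. Then $L'$ is isotopic to $S_\beta L^\beta$. By \eqref{eq:label}, its exterior is contactomorphic to $E^\beta_{m-1}\subset M$, and so it is tight.

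\medskip\noindent
{\em Step 4: the other side of $T'$.}
The torus $T'$ bounds the solid torus $V_1'=V_1\cup B$ around $F_1$. Removing an invariant collar gives a copy of $V_1'$ which is disjoint from $L'$. Hence $V_1'$ is tight. Its meridian has slope $\infty$ and its boundary has the integer slope $n+1$, so it is a standard neighborhood of a Legendrian knot.

By (T3), $T'$ has collars in $V_1'$ which realize both basic slices $(n,n+1)$. Cutting these along tori of slope $f$ gives collars which realize both basic slices $(f,n+1)$. By (T5), $L'$ is both a positive and a negative stabilization. In particular it is a stabilization of sign $-\beta$.
\end{proof}

\subsection{A stabilized knot with a filling}

\begin{proof}[Proof of Theorem~\ref{thm:mobius}]
Let $\beta$ be given by Proposition~\ref{prop:second}. Put $T=T^\beta_{p+2}$, and let $C$ be a Legendrian divide of $T$.

The torus $T$ lies in the standard neighborhood $N$, and in the coordinates of $N$ it has slope $-\frac12$. So $C$ is a $(2,-1)$-cable with twisting $0$. By Lemma~\ref{lem:mobius} it is filled by a decomposable M\"obius band.

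By Proposition~\ref{prop:second}, the boundary of $E^\beta_{m-1}$ has a collar in $E^\beta_{m-1}$ which is a basic slice $(m-1,m)$ of sign $-\beta$. By \eqref{eq:range} and \eqref{eq:label}, the layer between $T$ and $T^\beta_{m-1}$ is a stack, possibly empty, of slices $(j,j+1)$ of sign $\beta$. Apply (T4) to the union of this stack and the collar. We obtain a basic slice $(p+2,p+3)$ of sign $-\beta$ which is adjacent to $T$.

On the other side of $T$ lies the slice between $T^\beta_{p+1}$ and $T$, which has sign $\beta$. By Lemma~\ref{lem:mixed}, $C$ is stabilized in $M$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Fillings and closed Lagrangians}

Let $C\subset M_{n,p}$ be the knot of Theorem~\ref{thm:mobius}. It bounds a M\"obius band, so its class in $H_1(M_{n,p};\Z/2)$ is zero.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
The knot $C$ is stabilized, so Theorem~\ref{thm:flex} gives an exact cap of $C$. Translate the cap upward and concatenate it with the M\"obius filling. The result is a closed embedded Lagrangian surface. The primitives of $e^t\alpha$ on the two pieces are constant along the cylinder over $C$. They agree there after adding a constant, so the surface is exact.
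\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
A filling is a mod $2$ null-homology. Conversely, let $\Lambda$ be a nonempty Legendrian link with $[\Lambda]=0$. Theorems~\ref{thm:mobius} and~\ref{thm:flex} give $\varnothing\pd C\pd\Lambda$. Finally, $H_1(M_{n,p};\Z)=\Z/p$, so the condition is vacuous for odd $p$.
\end{proof}

The next statement is contained in \cite{LS}. Here the filling is obstructed by a Lagrangian surface instead of by gauge theory.

\begin{cor}\label{cor:nofill}
For $2n\leq p\leq4n-1$, the manifold $M_{n,p}$ has no Liouville filling.
\end{cor}

\begin{proof}
The completion of a Liouville filling contains the symplectization, and hence a closed exact Lagrangian. The translates of this Lagrangian in the $t$-direction form an exact Lagrangian isotopy, which extends to a Hamiltonian isotopy. A large translate is disjoint from the original. This contradicts Gromov's theorem \cite{Gr} that a closed exact Lagrangian in such a manifold cannot be displaced.
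\end{proof}

\begin{rmk}
By Lemma~\ref{lem:moves}, a stabilized knot has an exact cobordism to itself of Euler characteristic $-4$: apply (2) twice and then (1). Inserting copies of it gives closed exact Lagrangians of infinitely many topological types in each of our symplectizations.
\end{rmk}

\begin{rmk}
The filling and the destabilization of $C$ can be chosen to avoid a small ball. So the conclusions of Theorems~\ref{thm:closed}--\ref{thm:mobius} about fillings and closed Lagrangians persist in $M_{n,p}\#M'$, for any closed connected contact $3$-manifold $M'$, with the homological condition of Theorem~\ref{thm:fill} taken in the sum. The sum is tight when $M'$ is tight \cite{Co}.
\end{rmk}

\begin{rmk}
Nonorientable surfaces are unavoidable in Theorem~\ref{thm:fill}. The Ozsv\'ath--Szab\'o invariant of $M_{n,p}$ is nonzero, so the slice--Bennequin inequality holds in $[0,1]\times M_{n,p}$ \cite{HR}. An orientable filling $L$ of a knot gives $tb=-\chi(L)$, so that knot cannot be stabilized.
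\end{rmk}

\subsection{Questions}

We end with three problems which our methods leave open.

\begin{q}
Can the symplectization of a closed tight contact $3$-manifold contain an exact Lagrangian torus? Does the symplectization of $M_{1,2}$ contain an exact Klein bottle?
\end{q}

\begin{q}
Suppose that the contact homology of a closed contact $3$-manifold vanishes. Must its symplectization contain a closed exact Lagrangian?
\end{q}

\begin{q}
Suppose that the homology of the Legendrian DGA of a knot in the standard $\R^3$ vanishes. Must the knot have an exact Lagrangian cap? By Theorem~\ref{thm:flex}, it would suffice to find an exact cobordism with this knot at the negative end and a stabilized link at the positive end.
\end{q}

\end{document}
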